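# The almost sure high-frequency mixing rate of circle extensions of Anosov maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a mixing smooth Anosov diffeomorphism in any dimension, and let $P$ be the pressure of $-2\log J^u$. For a large class of Gaussian cocycles, including real analytic ones, we prove that the asymptotic spectral radius of the circle extension is almost surely exactly $e^{P/2}$. If $A$ preserves volume, the extension is almost surely exponentially mixing. For area-preserving surface maps and every smooth cocycle, we improve Naud's lower bound $e^{5P/2}$ to $e^{3P/2}$.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d$, with a smooth positive probability measure $m$. Let $A$ be a topologically mixing $C^\infty$ Anosov diffeomorphism of $M$, with unstable Jacobian $J^u$. Put
$$P=P_{\rm top}(-2\log J^u)<0,\qquad \rho_*=e^{P/2},\qquad e(t)=e^{2\pi i t}.$$
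A real function $\tau\in C^\infty(M)$ defines the extension $\widehat A_\tau(x,\omega)=(Ax,\omega+\tau(x))$ on $M\times\mathbb R/\mathbb Z$. On the $q$-th Fourier mode in $\omega$ it acts by $L_{q\tau}$, where $L_\sigma f=e(\sigma)\,f\circ A$. Define
$$\rho(\sigma)=\sup_{f,g\in C^\infty}\limsup_{n\to\infty}\Big|\int g\,L_\sigma^nf\,dm\Big|^{1/n},\qquad \rho_\infty(\tau)=\limsup_{\mathbb N\ni q\to\infty}\rho(q\tau).$$
Thus $\rho(\sigma)=\rho(-\sigma)\le1$ is the largest modulus of a Ruelle resonance of $L_\sigma$. On a torus the supremum is attained by trigonometric polynomials (Proposition 6(c)). If $A$ preserves $m$ and $q\ne0$, then $\rho(q\tau)$ is therefore the decay rate of the correlation of two analytic mean-zero observables $f(x)e(q\omega)$ and $g(x)e(-q\omega)$.

### Previous results

Naud [N] considered analytic, volume-preserving, $C^1$-small perturbations of linear Anosov maps of $\mathbb T^2$. He proved that $\rho_\infty(\tau)\ge e^{5P/2}$ for every analytic $\tau$. For Gaussian trigonometric polynomials of large degree, he proved almost sure superpolynomial mixing. He also proved that, with positive probability, $\rho(q\tau)\ge\rho_*e^{-\epsilon}$ for some $q\neq0$, and suggested that $\rho_*$ is the optimal bound. I know of no later improvement of these lower bounds.

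Faure and Weich [FW] conjectured that, generically, the asymptotic spectral gap is half the pressure of twice the potential. For one-dimensional open expanding maps they proved an upper bound exceeding this value by a quarter of an averaged expansion rate. Tsujii [T] had obtained the corresponding sharp-looking upper bound for generic suspensions of linear expanding circle maps. Moy [Mo] obtained a gap given by the same pressure at bounded frequency, for random covers of Anosov surfaces.

For random extensions of Anosov maps, Gossart [G] proved a central limit theorem for flat traces. It concerns finitely differentiable fields and times $n\le c\log q$, where $c$ decreases with the regularity, and it gives no spectral conclusion.

Generic superpolynomial mixing is due to Dolgopyat [Do]. Over surfaces, Leclerc [L] proved generic exponential mixing, building on Tsujii and Zhang [TZ]. These results do not identify the rate.

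### New results

Fix a smooth embedding $M\subset[-1,1]^{d'}$. On a torus, use the functions $\cos2\pi x_i$ and $\sin 2\pi x_i$. A *Gaussian field* is a random function
$$\tau=\tau_0+\sum_\nu X_\nu h_\nu ,$$
where the $X_\nu$ are independent standard normal variables, $\tau_0$ and the $h_\nu$ are real and smooth, and $\sum_\nu\|h_\nu\|_{C^k}<\infty$ for every $k$.

Let $b(K)$ be the infimum of the numbers $b\ge1$ such that each monomial of degree at most $K$, restricted to $M$, equals $\sum c_\nu h_\nu$ for some $c$ with $\|c\|_{\ell^2}\le b$. Call the field **rich** if $\log b(K)=o(K^2)$.

For example, on $\mathbb T^d$ the field
$$\tau_0+\varepsilon\sum_{\nu\in\mathbb Z^d}e^{-a|\nu|}\big(X_\nu\cos2\pi\nu\cdot x+X'_\nu\sin2\pi\nu\cdot x\big)$$
is rich for all $\tau_0$ and all $a,\varepsilon>0$. It is almost surely analytic if $\tau_0$ is. On any $M$ one can take $h_\nu=\varepsilon2^{-|\nu|}z^\nu$, where $z^\nu$ runs over the monomials.

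**Theorem 1.** *Let $\tau$ be a rich Gaussian field. Almost surely,*
$$\rho_\infty(\tau)=e^{P/2}.$$
*Moreover, there is $k=k(A)$ such that almost surely, for every $\varrho\in(\rho_*,1)$, there are $q_0,C$ with*
$$\Big|\int g\,L_{q\tau}^nf\,dm\Big|\le |q|^C\varrho^n\|f\|_{C^k}\|g\|_{C^k}\qquad(|q|\ge q_0,\ n\ge0).\tag{1}$$

When $A$ preserves $m$, define the mixing rate
$$R(\tau)=\sup_{\Phi,\Psi\in C^\infty}\limsup_{n\to\infty}\Big|\int(\Phi\circ\widehat A_\tau^n)\Psi-\int\Phi\int\Psi\Big|^{1/n},$$
with integrals taken against $dm\,d\omega$. Let $R_0<1$ be the corresponding rate for $A$ itself.

**Corollary 2.** *Suppose that $A$ preserves $m$ and $\tau$ is rich. Almost surely $\rho_*\le R(\tau)<1$, and $R(l\tau)\to\max(\rho_*,R_0)$ as the integer $l$ tends to infinity.*

Linear Anosov maps of $\mathbb T^2$ have $R_0=0$. So the exponent $1/2$ proposed by Naud cannot be improved, even for analytic cocycles.

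**Theorem 3.** *If $d=2$ and $A$ preserves $m$, then $\rho_\infty(\tau)\ge e^{3P/2}$ for every real $\tau\in C^\infty(M)$. For general $A$ there is $\beta>0$ such that every such $\tau$ satisfies*
$$\rho_\infty(\tau)\ge \exp\Big(\Big(\frac12+\frac d{1+\beta}\Big)P\Big).$$

**Theorem 4.** *On $\mathbb T^2$, let $\tau_N=\sum_{\lambda_j\le N}X_j\varphi_j$ be Naud's random trigonometric polynomial, where $(\varphi_j)$ is a real orthonormal basis of Laplace eigenfunctions with eigenvalues $\lambda_j$. For every $\epsilon>0$ there is $c>0$ such that, for large $N$, with probability at least $1-e^{-cN}$ some $q\ge1$ satisfies $\rho(q\tau_N)\ge\rho_*e^{-\epsilon}$.*

For the cat map, the bound valid for all $\tau$ rises from $0.090\ldots$ to $0.236\ldots$, and the almost sure value is $0.618\ldots$. I do not prove $\rho_\infty(\tau)\ge\rho_*$ for every $\tau$, nor almost surely for $\tau_N$ with $N$ fixed.

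The main new step is a form of the diagonal approximation valid for times up to an arbitrarily large multiple of $\log q$. An orbit segment of length $n$ lies in the zero set of many polynomials of degree $O(\sqrt n)$. Any orbit whose random phase is correlated with it must stay very near this zero set, and hyperbolicity allows only $e^{o(n)}$ such orbits. Producing vanishing polynomials by counting dimensions is the usual first step of the polynomial method, as in [Dv]. The use of positivity in frequency averages comes from [N].

## 2. Preliminaries

Write $\sigma^{(n)}=\sum_{0\le j<n}\sigma\circ A^j$ and $\phi=-\log J^u$. When $A^nx=x$, put $w_x=|\det(1-D_xA^n)|^{-1}$, and set
$$t_n(\sigma)=\sum_{A^nx=x}w_x\,e(\sigma^{(n)}(x)),\qquad Z_n=\sum_{A^nx=x}w_x^2 .$$
We use standard facts from [B, KH]. Since $w_x\asymp e^{\phi^{(n)}(x)}$ and $P_{\rm top}(\phi)=0$,
$$\sum_{A^nx=x}w_x=e^{o(n)},\qquad Z_n=e^{nP+o(n)}.\tag{2}$$

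Fix a small $\varepsilon_0>0$. Say that $x,y$ are *close on* $J\subset\mathbb Z$ if $|A^jx-A^jy|\le\varepsilon_0$ for all $j\in J$. By expansivity, two fixed points of $A^n$ that are close on $[0,n)$ coincide. The volume lemma, bounded distortion and the definition of pressure by separated sets give
$$m\{y:\ y\text{ is close to }x\text{ on }[0,n)\}\le Ce^{\phi^{(n)}(x)},\qquad\int e^{\phi^{(n)}}dm\le e^{nP+o(n)}.\tag{3}$$

View tangent spaces as subspaces of $\mathbb R^{d'}$. There is $\theta<1$ such that, if $x,y$ are close on $[0,l]$, then
$$\operatorname{dist}(y-x,E^s_x)\le C\theta^l+C|y-x|^2.\tag{4}$$
Indeed, the point $z=W^s_{\rm loc}(x)\cap W^u_{\rm loc}(y)$ satisfies $|z-y|\le C\theta^l$, and local stable manifolds are uniformly $C^2$. The same estimate holds with $[-l,0]$ and $E^u$.

**Lemma 5.** *There are $\beta\in(0,1)$ and $C$ such that, for every real smooth $\sigma$, the equation $\alpha=A^*\alpha+d\sigma$ has a real one-form solution with $\|\alpha\|_{C^\beta}\le C\|\sigma\|_{C^2}$. If $d=2$ and $A$ preserves $m$, every $\beta<1$ is allowed.*

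*Proof.* Let $p^s,p^u$ be the projections of the hyperbolic splitting. A solution is
$$\alpha=\sum_{j\ge0}d\sigma\circ DA^j\circ p^s-\sum_{j\ge1}d\sigma\circ DA^{-j}\circ p^u .$$
Normalize $\|\sigma\|_{C^2}=1$. The $j$-th terms have sup norm $O(\theta^j)$. The splitting is Hölder, so their Hölder norms grow at most exponentially. Interpolation gives the first claim.

On a surface the splitting is $C^1$ [HP]. Let $v$ denote a local unit section of $E^s$, and put $s_j=\|DA^j|_{E^s}\|=\prod_{i<j}s_1\circ A^i$. The $j$-th stable term evaluated on $v$ is $\pm s_j\cdot(d\sigma(v))\circ A^j$. Its gradient at $x$ is at most
$$Cs_j(x)\sum_{i\le j}\|D_xA^i\|\le C's_j(x)\|D_xA^j|_{E^u}\|,$$
which is bounded if $A$ preserves area. Hence its $C^\beta$ norm is $O(\theta^{(1-\beta)j})$. The unstable terms are treated in the same way. ∎

## 3. Estimates uniform in the cocycle

Fix $\beta$ as in Lemma 5. Given $k$, write $\langle\sigma\rangle=1+\|\sigma\|_{C^k}$ and
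$$c_n(\sigma)=\sup\Big\{\Big|\int gL_\sigma^nf\,dm\Big|:\ \|f\|_{C^k},\|g\|_{C^k}\le1\Big\}.$$
Thus $c_n\le c_0=1$.

**Proposition 6.** *Let $0<\delta<1$. For every sufficiently large $k$ there is $C$ such that the following hold for all real smooth $\sigma$.*

*(a) For $n\ge1$, $\ |t_n(\sigma)|\le Cn\,\langle\sigma\rangle^{d/(1+\beta)}\max(\rho(\sigma),\delta)^n$.*

*(b) There is a submultiplicative sequence $(a_n(\sigma))_{n\ge0}$ with*
$$c_n(\sigma)\le C\langle\sigma\rangle^Ca_n(\sigma),\qquad a_n(\sigma)\le C\langle\sigma\rangle^C\sum_{j=0}^n\delta^{n-j}c_j(\sigma).$$

*(c) If $\rho(\sigma)>\delta$, any dense subspace of $C^\infty(M)$ contains $f,g$ such that $\sum_n z^n\int gL^n_\sigma f\,dm$ has a pole on $|z|=1/\rho(\sigma)$.*

The proof uses the decomposition of Baladi and Tsujii [BT] into a triangular part and a trace class part, in charts whose size depends on $\sigma$. The exponent $d/(1+\beta)$ is the one in the fractal Weyl bound of Faure and Tsujii for flows [FT].

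*Proof.* **Step 1: rescaled charts.** Put $r=r_0\langle\sigma\rangle^{-1/(1+\beta)}$, where $r_0$ is small and independent of $\sigma,k,\delta$. Choose continuous inner products on $E^u,E^s$ for which $\|DA|_{E^s}\|$ and $\|DA^{-1}|_{E^u}\|$ are less than some $\lambda^{-1}<1$.

Let $(x_i)_{i\in I}$ be a maximal $c_1r$-separated set, with $c_1$ a small constant. Then $|I|\le Cr^{-d}$. Choose linear maps $U_i:\mathbb R^{d_u}\times\mathbb R^{d_s}\to T_{x_i}M$ taking the two factors isometrically onto $E^u$ and $E^s$. With $\alpha$ from Lemma 5, set
$$\kappa_i(y)=\exp_{x_i}(rU_iy),\qquad \ell_i(y)=\alpha(x_i)(rU_iy).$$
Take a partition of unity $(\chi_i)$ such that the $\chi_i\circ\kappa_i$ are supported in $\{|y|<1/8\}$ and uniformly bounded in $C^\infty$. Take a smooth $0\le\chi\le1$, supported in $\{|y|<1/4\}$ and equal to $1$ on $\{|y|\le1/8\}$. Regard these balls as subsets of $\mathbb T^d$.

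Define $\mathcal I:C^\infty(M)\to C^\infty(\mathbb T^d)^I$ and $\mathcal J$ in the opposite direction by
$$(\mathcal If)_i=e(-\ell_i)\,(\chi_if)\circ\kappa_i,\qquad \mathcal Ju=\sum_i\big(e(\ell_i)\chi u_i\big)\circ\kappa_i^{-1}.$$
Then $\mathcal J\mathcal I=1$. The operator $\mathcal M=\mathcal IL_\sigma\mathcal J$ therefore satisfies
$$\mathcal M^n=\mathcal IL_\sigma^n\mathcal J\quad(n\ge1),\qquad L_\sigma^n=\mathcal J\mathcal M^n\mathcal I\quad(n\ge0).\tag{5}$$
Its $(i,j)$ block is $u\mapsto G_{ij}\cdot u\circ T_{ij}$, where
$$T_{ij}=\kappa_j^{-1}A\kappa_i,\qquad G_{ij}=(\chi_i\circ\kappa_i)(\chi\circ T_{ij})\,e(\psi_{ij}),\qquad\psi_{ij}=\sigma\circ\kappa_i+\ell_j\circ T_{ij}-\ell_i .$$
A block vanishes unless $|Ax_i-x_j|\le Cr$, so each row and column has boundedly many nonzero blocks. For those blocks, the $T_{ij}$ are injective and uniformly bounded in $C^\infty$. As $r_0\to0$, $DT_{ij}$ is uniformly within $o(1)$ of a constant matrix $B=\operatorname{diag}(B_u,B_s)$, depending on $i,j$, with $\|B_u^{-1}\|,\|B_s\|\le\lambda^{-1}$. Since $|G_{ij}|\le1$, we get $\|\mathcal M\|_{L^2\to L^2}\le C_1$, with $C_1$ independent of $\sigma,k,\delta$.

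We have $\psi_{ij}(y)=\tilde\psi(rU_iy)$, where
$$\tilde\psi(v)=\sigma(\exp_{x_i}v)+\alpha(x_j)\big(\exp_{x_j}^{-1}A\exp_{x_i}v\big)-\alpha(x_i)v .$$
Clearly $\|\tilde\psi\|_{C^k}\le C_k\langle\sigma\rangle$. The equation for $\alpha$ and its Hölder bound give $|d\tilde\psi(0)|\le Cr^\beta\langle\sigma\rangle$. So the derivatives of $\psi_{ij}$ of orders $1,\dots,k$ are $O_k(r^{1+\beta}\langle\sigma\rangle)=O_k(1)$. Hence
$$\|G_{ij}\|_{C^k}\le C_k,\quad\text{uniformly in }\sigma.\tag{6}$$

**Step 2: a triangular decomposition.** In the Fourier basis, the entries of $\mathcal M$ are
$$\mathcal M(i,\xi;j,\zeta)=\int G_{ij}(y)\,e(\zeta\cdot T_{ij}y-\xi\cdot y)\,dy,\qquad\xi,\zeta\in\mathbb Z^d.$$
For frequencies use the norm $|\xi|=\max(|\xi_u|,|\xi_s|)$. Fix $1<\gamma<\lambda$ and $c>0$ with $\lambda-c\ge\gamma$ and $\lambda^{-1}+c\le\gamma^{-1}$. Put $\operatorname{lev}(0)=0$ and, for $\xi\neq0$,
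$$\operatorname{lev}(\xi)=\begin{cases}\lfloor\log_\gamma|\xi|\rfloor&\text{if }|\xi_s|>|\xi_u|,\\-\lfloor\log_\gamma|\xi|\rfloor&\text{otherwise.}\end{cases}$$
We claim that
$$\operatorname{lev}(\xi)\ge\operatorname{lev}(\zeta)\ \Longrightarrow\ |\mathcal M(i,\xi;j,\zeta)|\le C_k(1+|\xi|+|\zeta|)^{-k}.\tag{7}$$
If $|\xi-B^T\zeta|\ge c|\zeta|$ and $r_0$ is small, the gradient of the phase has size at least $c'(|\xi|+|\zeta|)$. The bound then follows from (6) by integration by parts.

Suppose instead that $|\xi-B^T\zeta|<c|\zeta|$. If $|\zeta|<\gamma$, both frequencies are bounded and the estimate is trivial. If $|\zeta|\ge\gamma$, then $\operatorname{lev}(\xi)<\operatorname{lev}(\zeta)$, for the following reasons.

- If $|\zeta_u|\ge|\zeta_s|$, then $|\xi_u|\ge\gamma|\zeta|$ and $|\xi_s|\le|\zeta|/\gamma$.
- If $|\zeta_s|>|\zeta_u|$, then $\operatorname{lev}(\zeta)\ge1$. Either $\operatorname{lev}(\xi)\le0$, or $|\xi|=|\xi_s|\le|\zeta|/\gamma$.

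This proves (7).

Put $\Theta=1+4C_1/\delta$, and let $\mathcal H$ be the Hilbert space with norm
$$\|u\|^2=\sum_{i,\xi}\Theta^{2\operatorname{lev}(\xi)}|\hat u_i(\xi)|^2.$$
It lies between the Sobolev spaces of orders $\pm a$, where $a=\log_\gamma\Theta$. Take $k\ge2a+2d+1$.

Write $\mathcal M=S+F$, where $S$ consists of the entries with $\operatorname{lev}(\xi)<\operatorname{lev}(\zeta)$. The part of $S$ lowering the level by exactly $l$ is an orthogonal sum of blocks of $\mathcal M$ between levels. Its norm on $\mathcal H$ is thus at most $C_1\Theta^{-l}$. Summing over $l\ge1$ gives $\|S\|\le\delta/4$.

By (7), the entries of $F$ in the normalized basis are $O((1+|\xi|+|\zeta|)^{-2d-1})$. Thus $F$ is trace class, and
$$\|F\|_{\rm tr}\le C|I|\le C\langle\sigma\rangle^{d/(1+\beta)}.\tag{8}$$
Let $\Pi$ be the projection onto the frequencies $|\xi|\le R_1$. By Schur's test, $R_1$ can be chosen independently of $\sigma$ so that $\|F-\Pi F\Pi\|\le\delta/4$.

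**Step 3: proof of (b) and (c).** Put $a_n=\|\mathcal M^n\|$. The definitions give
$$\|\mathcal If\|\le C\langle\sigma\rangle^C\|f\|_{C^k},\qquad\Big|\int g\,\mathcal Ju\,dm\Big|\le C\langle\sigma\rangle^C\|g\|_{C^k}\|u\|.$$
Together with (5), this proves the first inequality in (b).

The operators $V=\mathcal M(1-\Pi)$ and $W=(1-\Pi)\mathcal M$ have norm at most $\delta/2$, and
$$\mathcal M^n=V^n+\sum_{l=0}^{n-1}\mathcal M^{n-l}\Pi V^l,\qquad\mathcal M^n=W^n+\sum_{l=0}^{n-1}W^l\Pi\mathcal M^{n-l}.$$
Substituting the second identity into the first gives
$$a_n\le\sum_{j=0}^n(n-j+1)(\delta/2)^{n-j}\|\Pi\mathcal M^j\Pi\|\le\sum_{j=0}^n\delta^{n-j}\|\Pi\mathcal M^j\Pi\|.\tag{9}$$
The rank of $\Pi$ is $O(|I|)$. By (5), for $j\geq1$ each entry of $\Pi\mathcal M^j\Pi$ is a correlation $\int gL_\sigma^jf\,dm$. Here $f,g$ are smooth, independent of $j$, and have $C^k$ norm at most $C\langle\sigma\rangle^C$. So (9) proves (b). It also shows that the spectral radius of $\mathcal M$ is at most $\max(\rho(\sigma),\delta)$.

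The series in (c) equals $\int g\,\mathcal J(1-z\mathcal M)^{-1}\mathcal If\,dm$. By analytic Fredholm theory, $(1-z\mathcal M)^{-1}$ is meromorphic in $|z|<4/\delta$, so it has finitely many poles in $|z|\le1/\delta$. If $\rho(\sigma)>\delta$, the supremum defining $\rho(\sigma)$ is therefore attained by a pair $f,g$ whose series has one of these poles. The corresponding polar coefficient is a nonzero continuous bilinear form in $(f,g)$, so it is nonzero on any dense subspace. This proves (c).

**Step 4: proof of (a).** The operator $\mathcal M^n-S^n$ is trace class. The diagonal of $S^n$ vanishes because $S$ lowers the level. Hence
$$\operatorname{Tr}(\mathcal M^n-S^n)=\lim_{\epsilon\to0}\sum_{i,\xi}e^{-\epsilon\,\xi\cdot\xi}\,\mathcal M^n(i,\xi;i,\xi).$$
By (5), the $(i,i)$ block of $\mathcal M^n$ is $u\mapsto G\cdot u\circ T$, where $G,T$ are as in Step 1 with $A^n,\sigma^{(n)}$ in place of $A,\sigma$. The sum over $\xi$ is $\int G(y)H_\epsilon(Ty-y)\,dy$, where $H_\epsilon$ is a heat kernel on $\mathbb T^d$.

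On the support of $G$ we have $|Ty-y|<1/2$, and the fixed points of $T$ are nondegenerate. The integral therefore tends to $\sum_{A^nx=x}\chi_i(x)w_xe(\sigma^{(n)}(x))$. Summing over $i$ gives $\operatorname{Tr}(\mathcal M^n-S^n)=t_n(\sigma)$.

Consider the Fredholm determinant
$$\Delta(z)=\det\big(1-z(1-zS)^{-1}F\big)=\det\big((1-zS)^{-1}(1-z\mathcal M)\big).$$
Near $0$ its logarithmic derivative is $\operatorname{Tr}\big(S(1-zS)^{-1}-\mathcal M(1-z\mathcal M)^{-1}\big)$. Thus
$$\log\Delta(z)=-\sum_{n\ge1}t_n(\sigma)\frac{z^n}{n}.$$
On the disc $|z|<1/\max(\rho(\sigma),\delta)$, the function $\Delta$ has no zeros, and $\log|\Delta|\le\frac4{3\delta}\|F\|_{\rm tr}$.

Carathéodory's inequality says that if $\sum_{n\ge1}b_nz^n$ has real part at most $E$ on $|z|<R$, then $|b_n|\le2ER^{-n}$. Applying it to $\log\Delta$ and using (8) proves (a). ∎

## 4. Proof of Theorem 3

For an integer $Q\geq1$, the Fejér kernel $\sum_{|q|<Q}(1-|q|/Q)e(qt)$ is nonnegative and equals $Q$ at $t=0$. Expanding the square and keeping only the diagonal terms gives
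$$QZ_n\le\sum_{|q|<Q}(1-|q|/Q)\,|t_n(q\tau)|^2 .$$
Let $\varrho>\rho_\infty(\tau)$ and $\nu=d/(1+\beta)$. Only finitely many $q$ have $\rho(q\tau)>\varrho$, and for those we use (2). For the others we use Proposition 6(a) with $\delta\le\varrho$. This gives
$$QZ_n\le e^{o(n)}+Cn^2Q^{1+2\nu}\varrho^{2n}.$$
Take $Q=\lceil e^{n(\epsilon-P)}\rceil$ with $\epsilon>0$. The left side is $e^{\epsilon n+o(n)}$, so the first term on the right can be absorbed. Dividing by $Q$ and letting $n\to\infty$ gives $e^P\le e^{2\nu(\epsilon-P)}\varrho^2$.

Hence $\rho_\infty(\tau)\ge e^{(\nu+1/2)P}$. In the area-preserving surface case, let $\beta\to1$. ∎

## 5. Few orbits stay near an algebraic curve

Fix $\eta>0$, and put $K_n=\lceil2\sqrt n\rceil$. In Sections 5 and 6, constants and $o(n)$ terms depend only on $A$, $m$, the embedding and $\eta$. Write $\|p\|_1$ for the sum of the absolute values of the coefficients of a polynomial $p$.

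**Lemma 7.** *For each $1\le i<j\le d'$, let $p_{ij}$ be a real polynomial in two variables, of degree at most $K_n$, with $\|p_{ij}\|_1=1$. Put*
$$V=\{z\in M:\ |p_{ij}(z_i,z_j)|\le e^{-\eta n}\text{ for all }i<j\}.$$
*For large $n$, the set $\bigcap_{0\le l<n}A^{-l}V$ can be partitioned into $\exp(O(n^{5/6}\log n))$ classes such that any two points of a class are close on $[0,n)$.*

*Proof.* **Step 1: nearly straight pieces.** Let $p$ be one of the polynomials, and let $K=K_n$. For $z\in[-1,1]^2$ and $0<s\le1$, put $\tilde p(v)=p(z+sv)$. Then
$$1=\|p\|_1\le(2/s)^K\|\tilde p\|_1\le(C/s)^K\max_{[-1,1]^2}|\tilde p| .$$
The last inequality follows by expanding $\tilde p$ in products of Chebyshev polynomials. Define $s$ by $(s/C)^K=2e^{-\eta n}$. For large $n$ we have $s\le e^{-\eta\sqrt n/3}$.

Choose $t\in(e^{-\eta n},2e^{-\eta n})$ such that $\pm t$ are regular values of $p$. By the intermediate value theorem, every $z\in[-1,1]^2$ with $|p(z)|\le e^{-\eta n}$ lies within $2s$ of the smooth curve $\Gamma=\{p^2=t^2\}\subset\mathbb R^2$.

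Cover the plane by finitely many closed sectors of a small fixed angle $\epsilon_1$. For each sector, consider the subset of $\Gamma$ where $\nabla p$ lies in that sector. It is defined by one equation and two non-strict inequalities of degree at most $2K$. By Milnor's bound [Mi], such a planar set has $O(K^2)$ connected components.

Two points of one component are joined within it by an arc of $\Gamma$ whose tangent stays in a sector of angle $\epsilon_1$. The chord between them lies in that sector, up to sign. So any two chords $v,v'$ of one component satisfy $|v\wedge v'|\le\epsilon_1|v||v'|$.

To each $z\in V$ and each pair $i<j$, assign one such component for $p_{ij}$ within $2s$ of $(z_i,z_j)$. This partitions $V$ into at most $n^C$ *pieces*. Call a chord of a piece *long* if its length is at least $\sqrt s$. For large $n$, two long chords $v,v'\in\mathbb R^{d'}$ of one piece satisfy
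$$|v_iv_j'-v_jv_i'|\le\epsilon_1|v||v'|+Cs(|v|+|v'|+s)\le2\epsilon_1|v||v'|\qquad(i<j).$$
Thus their directions agree, up to sign, within $O(\epsilon_1)$.

**Step 2: two types of pieces.** There is $a>0$ such that, for all $x$, each unit vector of $\mathbb R^{d'}$ has distance at least $4a$ from $E_x^s$ or from $E_x^u$. Take $\epsilon_1$ small, and refine the pieces by a fixed, sufficiently fine partition of $M$. By continuity of the splitting, each piece can then be assigned one of two types:

- type $+$: every long chord $y-x$ has $\operatorname{dist}(y-x,E^s_x)\ge2a|y-x|$;
- type $-$: every long chord $y-x$ has $\operatorname{dist}(y-x,E^u_x)\ge2a|y-x|$.

We also arrange that the quadratic term in (4) is at most $a|y-x|$ on each piece.

If $x,y$ lie in one piece of type $+$ and are close on $[0,l]$, then (4) gives
$$|x-y|\le\max(\sqrt s,\ C\theta^l/a).$$
The time-reversed statement holds for type $-$. Now $A^{\pm1}$ are Lipschitz and $\sqrt s\le e^{-\eta\sqrt n/6}$. Hence there is an integer $C_0$ such that, for large $n$ and all integers $1\le l\le n^{1/3}$:

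- $(+)$ Two points of one piece of type $+$ that are close on $[0,C_0l]$ are close on $[-l,0]$.
- $(-)$ Two points of one piece of type $-$ that are close on $[-C_0l,0]$ are close on $[0,l]$.

**Step 3: coding.** Put $u=\lfloor n^{1/6}\rfloor$ and $U=u^2$. Fix a finite partition of $M$ into *atoms* of diameter at most $\varepsilon_0$. Cut $[0,n)$ into blocks of length $U$.

Attach a record to each orbit staying in $V$ during $[0,n)$. In the first $C_0$ blocks and in the incomplete last block, record the atom at every time. In each other block $[j_0,j_0+U)$, record:

1. the first time $t$ in the block at which the orbit is in a piece of type $-$, with $t=j_0+U$ if there is none;
2. the atoms visited at those times of the block that lie in $[t-(C_0+1)u,t]$;
3. the pieces visited at those times of the block that lie in $(j_0+u\mathbb Z)\cup\{t\}$.

The number of possible records is at most
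$$\exp\big(O(U)+(n/U)\,O(u\log n)\big)=\exp(O(n^{5/6}\log n)).$$

We show, block by block, that two points with the same record are close on $[0,n)$. This is clear in the fully recorded blocks. Consider another block, and suppose the points are close on $[0,j_0)$.

We first show that they are close at all times of the block up to $t$. If $t-(C_0+1)u\le j_0$, this is item 2. Otherwise, let $j$ be the element of $j_0+u\mathbb Z$ in $[t-(C_0+1)u,\,t-C_0u)$. The points are close on $[j,j+C_0u]$ by item 2. At time $j$ they lie in one piece of type $+$, by items 1 and 3. So $(+)$ makes them close on $[j-u,j]$. Repeating this at $j-u,j-2u,\dots$ reaches $j_0$.

If $t=j_0+U$, the block is finished. Otherwise the points are close on $[0,t]$, with $t\ge C_0U$, and at time $t$ they lie in one piece of type $-$. Then $(-)$ with $l=U$ makes them close on the rest of the block. ∎

## 6. Correlated orbits

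For a Gaussian field $\tau$ and a real signed measure $\mu$, define the Hilbert seminorm $\|\mu\|_*=(\sum_\nu\mu(h_\nu)^2)^{1/2}$. Then
$$|\mathbb E\,e(\mu(\tau))|=\exp(-2\pi^2\|\mu\|_*^2).\tag{10}$$
By Cauchy–Schwarz, $|\mu(p)|\le b(K)\|p\|_1\|\mu\|_*$ whenever $\deg p\le K$. We shall assume
$$b(2K_n)\le e^{\eta n}.\tag{11}$$
A rich field satisfies (11) for every $\eta>0$ and all large $n$.

Put $\mu_x=\sum_{0\le j<n}\delta_{A^jx}$, so that $\mu_x(\tau)=\tau^{(n)}(x)$. Write $x\sim y$ if $\|\mu_x-\mu_y\|_*\le e^{-3\eta n}$. Write $(x,x')\approx(y,y')$ if
$$\|a(\mu_x-\mu_y)+a'(\mu_{x'}-\mu_{y'})\|_*\le e^{-3\eta n}\quad\text{for some real }a,a'\ge1 .$$
Both relations are symmetric, and $x\sim y$ implies $(x,x)\approx(y,x)$.

**Proposition 8.** *Assume (11). With sums taken over fixed points of $A^n$,*
$$(m\times m)\{x\sim y\}\le e^{nP+o(n)},\tag{12}$$
$$\sum_{x\sim y}w_xw_y\le e^{nP+o(n)},\qquad\sum_{(x,x')\approx(y,y')}w_xw_{x'}w_yw_{y'}\le e^{2nP+o(n)}.\tag{13}$$

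*Proof.* Fix any $x,x'\in M$. Polynomials in two variables of degree at most $K_n$ form a space of dimension greater than $2n$. So for each $i<j$ there is such a polynomial $p_{ij}(z_i,z_j)$, with $\|p_{ij}\|_1=1$, vanishing on the supports of $\mu_x$ and $\mu_{x'}$.

Suppose $(x,x')\approx(y,y')$. Test against $p_{ij}^2$, which is nonnegative and has $\|p_{ij}^2\|_1\le1$. This gives
$$\mu_y(p_{ij}^2)+\mu_{y'}(p_{ij}^2)\le a\mu_y(p_{ij}^2)+a'\mu_{y'}(p_{ij}^2)\le b(2K_n)e^{-3\eta n}\le e^{-2\eta n}.$$
Hence the orbits of $y$ and $y'$ stay during $[0,n)$ in the set $V$ of Lemma 7, which depends only on $(x,x')$. So $y$ and $y'$ lie in a union of $e^{o(n)}$ classes.

Each class contains at most one fixed point of $A^n$. Among fixed points of $A^n$, each point therefore has at most $e^{o(n)}$ partners for $\sim$, and each pair has at most $e^{o(n)}$ partners for $\approx$. By symmetry and $2st\le s^2+t^2$, the sums in (13) are at most $e^{o(n)}Z_n$ and $e^{o(n)}Z_n^2$. Now use (2).

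For (12), symmetry allows us to assume $\phi^{(n)}(y)\le\phi^{(n)}(x)$, at the cost of a factor $2$. For fixed $x$, each class containing such a $y$ has volume at most $Ce^{\phi^{(n)}(x)}$ by (3). The total is at most $e^{o(n)}\int e^{\phi^{(n)}}dm\le e^{nP+o(n)}$. ∎

## 7. The almost sure upper bound

From now on take $\delta=\rho_*/2$, and fix a large $k$ for which Proposition 6 holds. Let $\tau$ be rich, and let $\epsilon>0$ satisfy $\varrho:=\rho_*e^{2\epsilon}<1$. The parameter $\eta$ is chosen below.

For large $n$ and $q\ge e^{4\eta n}$, (10) and (12) give
$$\begin{aligned}\mathbb E\Big|\int gL^n_{q\tau}f\,dm\Big|^2&\le\|f\|_\infty^2\|g\|_\infty^2\iint\exp\big(-2\pi^2q^2\|\mu_x-\mu_y\|_*^2\big)\,dm(x)\,dm(y)\\&\le\|f\|_\infty^2\|g\|_\infty^2\Big(e^{nP+o(n)}+\exp(-e^{2\eta n})\Big).\end{aligned}$$

Let $(\varphi_l)$ be an orthonormal basis of Laplace eigenfunctions on $M$. Since $k$ is large, the coefficients of all functions in the unit ball of $C^k$ are bounded by a single sequence $(b_l)$ with $\sum b_l\|\varphi_l\|_\infty<\infty$. Expand $f$ and $g$ in this basis and apply the preceding estimate to each pair of eigenfunctions. We obtain
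$$\mathbb E\,c_n(q\tau)\le C(\rho_*e^\epsilon)^n\qquad(n\ge0,\ q\ge e^{4\eta n}).$$
The finitely many small $n$ are absorbed in $C$.

Put $n(q)=\lfloor(\log q)/(4\eta)\rfloor$. Since $\delta<\rho_*$,
$$\mathbb E\sum_{j=0}^{n(q)}\delta^{n(q)-j}c_j(q\tau)\le C(\rho_*e^\epsilon)^{n(q)}.$$
By Markov's inequality and the Borel–Cantelli lemma, almost surely the sum is at most $q^2(\rho_*e^\epsilon)^{n(q)}$ for all large $q$. Proposition 6(b) then gives, for all large $q$,
$$a_{n(q)}(q\tau)\le q^{C_2}(\rho_*e^\epsilon)^{n(q)},\qquad \sup_ja_j(q\tau)\le q^{C_2}.$$
The exponent $C_2$ comes only from Proposition 6, so it does not depend on $\eta$ or $\epsilon$.

Choose $\eta=\epsilon/(8C_2)$. For large $q$ we have $q\le e^{8\eta n(q)}$, and hence $a_{n(q)}(q\tau)\le\varrho^{n(q)}$. Divide an arbitrary $n$ by $n(q)$ with remainder. Submultiplicativity gives
$$a_n(q\tau)\le q^{C_2}\varrho^{\,n-n(q)}\le q^{C}\varrho^n .$$
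Proposition 6(b) now yields (1), and negative $q$ follow by complex conjugation. Letting $\epsilon\to0$ along a sequence proves (1) almost surely for all $\varrho\in(\rho_*,1)$. In particular, $\rho_\infty(\tau)\le\rho_*$ almost surely.

## 8. The almost sure lower bound

**Proposition 9.** *Let $\eta>0$ satisfy $e^{-7d\eta}>1/2$. There is $n_0$, independent of the field, with the following property. If $n\ge n_0$ and a Gaussian field $\tau$ satisfies (11), then with probability at least*
$$1-e^{-\eta n}\big(1+\mathbb E\|\tau\|_{C^k}\big)$$
*some integer $q\in[e^{4\eta n},e^{5\eta n}]$ has $\rho(q\tau)\ge\rho_*e^{-7d\eta}$.*

*Proof.* Put $Q_0=e^{4\eta n}$ and $Q=\lceil e^{5\eta n}\rceil$. Split
$$|t_n(q\tau)|^2=\sum_{x,y}w_xw_y\,e\big(q(\mu_x-\mu_y)(\tau)\big)=\operatorname{near}(q)+\operatorname{far}(q)$$
according to whether $x\sim y$ or not. Both parts are real and even in $q$.

*The near part.* It contains all the terms $x=y$, so positivity of the Fejér kernel gives
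$$\sum_{|q|<Q}(1-|q|/Q)\operatorname{near}(q)\ge QZ_n .$$
By (13) and (2), $|\operatorname{near}(q)|\le e^{o(n)}Z_n$ for every $q$, including $q=0$. The frequencies $|q|<Q_0$ thus contribute at most $Q_0e^{o(n)}Z_n=o(QZ_n)$. For large $n$ and every realization of $\tau$, it follows that
$$\sum_{Q_0\le q<Q}(1-q/Q)\operatorname{near}(q)\ge\tfrac13QZ_n.\tag{14}$$

*The far part.* Put $Y=\sum_{Q_0\le q<Q}(1-q/Q)\operatorname{far}(q)$. By (10),
$$\mathbb EY^2\le\sum_{x\not\sim y,\ x'\not\sim y'}w_xw_yw_{x'}w_{y'}\sum_{Q_0\le q,q'<Q}\exp\big(-2\pi^2\|qv+q'v'\|_*^2\big),$$
where $v=\mu_x-\mu_y$ and $v'=\mu_{x'}-\mu_{y'}$.

If $(x,x')\not\approx(y,y')$, taking $a=q/Q_0$ and $a'=q'/Q_0$ shows that $\|qv+q'v'\|_*>e^{\eta n}$. By (2), these terms total at most $Q^2e^{o(n)}\exp(-e^{2\eta n})$.

For the remaining terms, use $\|v\|_*>e^{-3\eta n}$. For fixed $q'$ there is a real $q_*$ such that $\|qv+q'v'\|_*^2\ge\|v\|_*^2(q-q_*)^2$ for all $q$. The sum over $q$ is therefore $O(e^{3\eta n})$. By (13),
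$$\mathbb EY^2\le Qe^{3\eta n}e^{2nP+o(n)}=(QZ_n)^2e^{-2\eta n+o(n)}.$$
By Chebyshev's inequality, $|Y|\le QZ_n/12$ with probability at least $1-e^{-\eta n}$ for large $n$.

*Conclusion.* On this event, (14) gives an integer $q\in[Q_0,Q)$ with $|t_n(q\tau)|^2\ge Z_n/4$. By Markov's inequality, $\|\tau\|_{C^k}\le e^{\eta n}$ outside an event of probability at most $e^{-\eta n}\mathbb E\|\tau\|_{C^k}$. When both bounds hold, Proposition 6(a) gives
$$\tfrac12\sqrt{Z_n}\le Cn\,e^{6d\eta n}\max(\rho(q\tau),\delta)^n .$$
By (2), for large $n$ the maximum is at least $\rho_*e^{-7d\eta}$. This number exceeds $\delta$, so it is a lower bound for $\rho(q\tau)$. ∎

**End of the proof of Theorem 1.** For a rich field, Proposition 9 applies for all large $n$, and the failure probabilities are summable. By Borel–Cantelli, $\rho_\infty(\tau)\ge\rho_*e^{-7d\eta}$ almost surely. Let $\eta\to0$ along a sequence and combine with Section 7. ∎

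**Proof of Theorem 4.** Take $n=\lfloor N/(144\pi^2)\rfloor$. A monomial of degree at most $2K_n\le6\sqrt n$ in $\cos2\pi x_i$ and $\sin2\pi x_i$ has $L^2$ norm at most $1$. It involves only eigenvalues at most $144\pi^2n\le N$. So $b(2K_n)=1$ for the field $\tau_N$, and (11) holds. Also $\mathbb E\|\tau_N\|_{C^k}=O(N^C)$. Apply Proposition 9 with $\eta$ small enough that $7d\eta\le\epsilon$. ∎

## 9. Proof of Corollary 2

Expanding smooth observables in the fibre gives
$$\int(\Phi\circ\widehat A_\tau^n)\Psi\,dm\,d\omega=\sum_{q\in\mathbb Z}\int\Psi_{-q}\,L^n_{q\tau}\Phi_q\,dm.\tag{15}$$
The $C^k$ norms of $\Phi_q$ and $\Psi_q$ decay faster than any power of $|q|$. Taking single modes shows that $R(\tau)\ge\max(\rho_\infty(\tau),R_0)$. Every positive integer multiple $l\tau$ is rich, so almost surely $R(l\tau)\ge\max(\rho_*,R_0)$ for all $l\ge1$.

Fix $\varrho\in(\rho_*,1)$. If $l\ge q_0$, then (1) applies to every nonzero mode of $l\tau$. Thus (15) gives $R(l\tau)\le\max(\varrho,R_0)$, which proves the limit.

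It remains to show that $R(\tau)<1$. By (1), the modes $|q|\ge q_0$ contribute $O(\varrho^n)$ to (15). So it suffices to prove $\rho(q\tau)<1$ for each $q\ge1$.

Suppose that $\rho(q\tau)=1$. By Proposition 6(c), the generating series of some correlation has a pole at a point $z_0$ with $|z_0|=1$. The operator $L_{q\tau}$ is unitary on $L^2(m)$. By the spectral theorem, $(1-t)(1-tz_0L_{q\tau})^{-1}$ converges strongly, as $t\uparrow1$, to the projection onto $\ker(1-z_0L_{q\tau})$. The pole forces this kernel to contain some $u\neq0$.

Then $|u|\circ A=|u|$, so $|u|$ is constant by ergodicity. For every $l\geq1$, the function $u^l$ is an $L^2$ eigenfunction of $L_{lq\tau}$. Hence the powers of $L_{lq\tau}$ do not tend weakly to zero, and $\rho(lq\tau)=1$ for all $l$. This contradicts $\rho_\infty(\tau)=\rho_*<1$. ∎
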